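# Algebraic families of rationally connected varieties violating the Hasse principle, and the parity problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to\mathbb P^1$ be a family of rationally connected varieties over a number field, whose rational members are everywhere locally soluble and have a Brauer–Manin obstruction. We ask whether the total space must have such an obstruction. The degenerate fibers of such a family are pseudo-split, but need not be split. We prove the fibration theorem of Harari and Harpaz–Wittenberg in the presence of arbitrarily many pseudo-split fibers, over closed points of arbitrary degree, under a coprimality condition. Without this condition, we prove that the fibration theorem for pseudo-split fibers is equivalent to a statement of Chowla type on the prime factors of values of polynomials.

## 1. Introduction

The Brauer–Manin obstruction is expected to account for all violations of the Hasse principle on rationally connected varieties. This was conjectured for rational surfaces in [CTS80] and later in general by Colliot-Thélène. Even for del Pezzo surfaces of degree $4$ it is open; see [CTSk26] for recent progress over $\mathbb Q$.

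Colliot-Thélène and Poonen [CTP00] found algebraic families over $\mathbb P^1$ in which every rational member violates the Hasse principle. Huang and Liang [HL23] constructed such families of del Pezzo surfaces of degree $4$ over every number field. They also showed that the total space has a Brauer–Manin obstruction, by checking that each closed fiber is split and applying Harari's theorem. By contrast, Bright [Br18] gave conditions under which algebraic classes on the generic fiber obstruct almost no member. We study whether *every* family of violations is caused by an obstruction on its total space.

Let $K$ be a number field. A *pencil* is a dominant morphism $f:X\to\mathbb P^1_K$, with $X$ smooth, projective and geometrically integral, whose geometric generic fiber is rationally connected. The fibration method aims at the following property.

**(F)** *For every thin set $Z\subset\mathbb P^1(K)$, the union of the sets $X_t(\mathbf A_K)^{\mathrm{Br}}$, over the smooth fibers with $t\in\mathbb P^1(K)\setminus Z$, is dense in $X(\mathbf A_K)^{\mathrm{Br}}$.*

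For a closed point $m\in\mathbb P^1$, the absolute Galois group $\Gamma_m$ of $K(m)$ permutes the set $\mathcal Y_m$ of components of multiplicity one of the geometric fiber. This set is nonempty by [GHS03]. The fiber is *split* if $\Gamma_m$ has a fixed point. It is *pseudo-split* [LSS20] if each element of $\Gamma_m$ has one.

Harari [Ha94, Ha97] proved (F) when all fibers but one rational fiber are split. Harpaz and Wittenberg [HW16] proved it when the non-split locus has degree at most $2$. Using a theorem of Matthiesen [Ma18], they also proved it when $K=\mathbb Q$ and this locus consists of rational points. Further cases appear in [HWW22]. These unconditional results restrict the number or the degrees of the non-split fibers. Local solubility of the rational members imposes no such restriction: it forces only pseudo-splitness.

Let $N$ be the order of the finite group $\mathrm{Br}(X_\eta)/\mathrm{Br}(K(t))$, where $X_\eta$ is the generic fiber. We call a fiber *mild* if it is pseudo-split and the greatest common divisor of $N$ and the lengths of all orbits in $\mathcal Y_m$ is $1$. Split fibers are mild.

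**Theorem 1.1.** *Let $f$ be a pencil whose fibers are mild outside a finite set $M\subset\mathbb P^1(K)$. Assume that $|M|\le2$ or that $K=\mathbb Q$. Then (F) holds.*

The mild fibers may be arbitrary in number and degree, and transcendental Brauer classes are allowed. For general pseudo-split fibers a new difficulty appears. In §2 we formulate a statement (P), which says that weighted counts of the prime factors of polynomial values obey no constraint beyond abelian reciprocity. This is the only remaining difficulty.

**Theorem 1.2.** *For a number field $K$, the following are equivalent.*

1. *Every pencil over $K$ with pseudo-split fibers satisfies (F).*
2. *Every such pencil whose generic fiber is birational to a torsor under a torus satisfies (F).*
3. *Statement (P) holds over $K$.*

**Corollary 1.3.** *Let $f$ be a pencil in which all but finitely many rational fibers are everywhere locally soluble. Assume either the hypotheses of Theorem 1.1 or (P). Then all but finitely many rational fibers have a Brauer–Manin obstruction to the Hasse principle if and only if $X$ has one.*

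We do not prove (P), so the general question is reduced to it but not settled. We also prove nothing new about the conjecture of [CTS80] for a single surface. Proposition 5.2 shows that a case of (P) cannot be avoided, already for pencils of Châtelet surfaces.

Our framework is Harari's: the formal lemma, specialization of the Brauer group, and auxiliary places. The variety in §5 is modelled on one in [HW16, §9]. The parity condition in Proposition 5.2 is known for individual norm equations; see [CT14] and [BB14]. The new step is to attach to each pseudo-split fiber a class function which controls the local invariants, and to determine when it can be removed.

### Organization of the paper

In §2 we introduce these class functions and state (P). In §3 we attach them to a pencil. In §4 we prove Theorem 1.1, the implication (3)⇒(1) of Theorem 1.2, and Corollary 1.3. The implication (2)⇒(3) and two examples are in §5.

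### Notation

We write $\Gamma_F$ for the absolute Galois group of $F$. A finite place also denotes its normalized valuation. For a finite set $S$ of places of $K$, the notation $w\nmid S$ means that $w$ lies above no place of $S$. Signs are chosen so that $\mathrm{inv}_w(\chi,c)=w(c)\chi(\mathrm{Frob}_w)$ for an unramified character $\chi$, and so that the cyclic algebra $(\chi,g)$ has residue $\chi$ at a simple zero of $g$.

## 2. Cyclic characters

In this section $A$ is a finite abelian group.

**Definition 2.1.** A *cyclic character* of a profinite group $\Gamma$ is a class function $\varphi:\Gamma\to A$ which factors through a finite quotient and satisfies $\varphi(\sigma^n)=n\varphi(\sigma)$ for all $\sigma\in\Gamma$ and $n\in\mathbb Z$.

For example, on $(\mathbb Z/2)^2$ the $\mathbb Z/2$-valued indicator function of one nonzero element is a cyclic character. It is not a homomorphism.

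**Lemma 2.2.** *If a cyclic character $\varphi$ restricts to a homomorphism on an open subgroup $H$ of index $d$, then $d\varphi$ is a homomorphism.*

*Proof.* Let $\mathrm{Ver}:\Gamma\to H^{\mathrm{ab}}$ be the transfer. If the orbits of $\sigma$ on $\Gamma/H$ have representatives $g_j$ and lengths $d_j$, then
$$\varphi|_H(\mathrm{Ver}\,\sigma)=\sum_j\varphi(g_j^{-1}\sigma^{d_j}g_j)=\sum_jd_j\varphi(\sigma)=d\varphi(\sigma).\qquad\square$$

Let $F/K$ be finite and let $\varphi$ be a cyclic character of $\Gamma_F$. Let $S$ contain the archimedean places and the places below those where $\varphi$ ramifies. Define a homomorphism
$$\varphi_S:F^*\to A,\qquad \varphi_S(c)=\sum_{w\nmid S}w(c)\,\varphi(\mathrm{Frob}_w).$$

**Lemma 2.3.**

1. *If $F'/F$ is finite and $c\in F'^*$, then $\varphi_S(N_{F'/F}c)=(\varphi|_{\Gamma_{F'}})_S(c)$.*
2. *The function $\varphi$ is a homomorphism if and only if $\varphi_S$ vanishes on $F^*\cap\mathcal O$ for some open subgroup $\mathcal O$ of $\prod_{w\mid S}F_w^*$.*

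*Proof.* For $w'\mid w$ of residue degree $f$ we have $\varphi(\mathrm{Frob}_{w'})=f\varphi(\mathrm{Frob}_w)$. This gives (1).

If $\varphi$ is a homomorphism, the vanishing in (2) is Artin reciprocity. Conversely, the vanishing says that $w\mapsto\varphi(\mathrm{Frob}_w)$ defines a homomorphism on a ray class group. By class field theory it equals $w\mapsto\chi(\mathrm{Frob}_w)$ for a homomorphism $\chi$. Chebotarev's theorem gives $\varphi=\chi$. $\square$

A *datum* consists of pairwise non-conjugate elements $\theta_1,\dots,\theta_r\in\bar K$ and cyclic characters $\varphi_i:\Gamma_{K(\theta_i)}\to A$. A finite set $S$ is *admissible* if it contains the archimedean places and the places that ramify in the fields $K(\theta_i)$ or in the extensions cut out by the $\varphi_i$. The datum is *balanced* if
$$\sum_i\sum_{w\mid v}\varphi_i(\mathrm{Frob}_w)=0$$
for almost all $v$. By Chebotarev's theorem this then holds for every $v$ outside an admissible set.

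Let $A^\circ\subset A$ be the annihilator of the group of characters $\xi:A\to\mathbb Q/\mathbb Z$ for which all the $\xi\circ\varphi_i$ are homomorphisms. For $t\in K$ different from the $\theta_i$, put
$$\Phi_S(t)=\sum_i\varphi_{i,S}(t-\theta_i).$$
By Lemma 2.3(2), the class of $\Phi_S(t)$ modulo $A^\circ$ is a locally constant function of $t\in\prod_{v\in S}K_v$. Our statement is that there is no further constraint.

**(P)** *For every balanced datum, every admissible $S$ and every open set $\Omega\subset\prod_{v\in S}K_v$, the set of values of $\Phi_S$ on $K\cap\Omega$ is stable under translation by $A^\circ$.*

This is an analogue of the conjecture that the Liouville function changes sign on the values of a polynomial; see [Te24] for that problem.

## 3. Local invariants near the degenerate fibers

Fix a pencil $f$. Choose a finite subgroup $B\subset\mathrm{Br}(X_\eta)$ which surjects onto $\mathrm{Br}(X_\eta)/\mathrm{Br}(K(t))$ and whose order involves only primes dividing $N$. Choose a dense open set $U\subset\mathbb P^1$ over which $f$ is smooth and such that $B\subset\mathrm{Br}(X_U)$. We take the coordinate $t$ so that $\infty\in U$. Put $D=\mathbb P^1\setminus U$, and write $\theta_m\in K(m)$ for the coordinate of $m\in D$.

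Let $A=\mathrm{Hom}(B,\mathbb Q/\mathbb Z)$. A point $x\in X_U(K_v)$ defines $e_v(x)\in A$ by $\alpha\mapsto\mathrm{inv}_v\alpha(x)$. For an adelic point $z$ of a fiber over $U(K)$, put $e(z)=\sum_ve_v(z_v)$.

Let $m\in D$ and $Y\in\mathcal Y_m$, with stabilizer $\Gamma_Y\subset\Gamma_m$. Let $Y^\circ\subset Y$ be the locus where $f$ is smooth, viewed over the field of definition of $Y$. The residues of the elements of $B$ give a homomorphism $\pi_1(Y^\circ)\to A$. Let $I_Y$ be the image of the geometric fundamental group. We obtain a homomorphism $\rho_Y:\Gamma_Y\to A/I_Y$. Viewing its values as cosets, set
$$R_m(\sigma)=\bigcup_{Y\in\mathcal Y_m,\ \sigma Y=Y}\rho_Y(\sigma)\subset A\qquad(\sigma\in\Gamma_m).$$
This set depends only on the conjugacy class of $\sigma$.

Fix a finite Galois extension $L/K$ containing all the $K(m)$, such that $\Gamma_L$ fixes every $Y$ and is killed by every $\rho_Y$. Then $R_m(\sigma)$ depends only on the image of $\sigma$ in $\mathrm{Gal}(L/K(m))$, and $0\in R_m(1)$.

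For almost all $v$, the closure of $D$ is étale at $v$ and disjoint from $\infty$. For $t\in U(K_v)$ there is then at most one pair $(m,w)$, with $w\mid v$ a place of $K(m)$, such that $n=w(t-\theta_m)>0$. In that case $w$ has degree one over $v$, and we say that $t$ *meets $(m,w)$ with multiplicity $n$*.

**Lemma 3.1.** *There is a finite set $S_0$ such that the following hold for $v\notin S_0$ and $t\in U(K_v)$.*

1. *If $t$ does not meet $D$, there is $x\in X_t(K_v)$ with $e_v(x)=0$.*
2. *If $t$ meets $(m,w)$ with multiplicity $n$, then for each $r\in R_m(\mathrm{Frob}_w)$ there is $x\in X_t(K_v)$ with $e_v(x)=nr$.*
3. *If $t$ meets $(m,w)$ with multiplicity $1$ and $X_t(K_v)\ne\varnothing$, then $\mathrm{Frob}_w$ fixes an element of $\mathcal Y_m$.*

*Proof.* Spread out $X$, $f$, $U$, $B$, the $Y^\circ$ and their residue covers over the ring of $S_0$-integers. Enlarge $S_0$ so that $L/K$ is unramified and $|B|$ is invertible outside $S_0$. We may also assume that reduction preserves the geometric components of the fibers over $D$, their multiplicities and the groups $I_Y$. Finally, we may assume that the residue fields are large enough for the Lang–Weil estimates below.

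In case (1), the reduced fiber is smooth and geometrically integral, so it has a rational point. This point lifts to an integral point, on which $B$ vanishes.

In case (2), choose $Y$ fixed by $\mathrm{Frob}_w$ with $r\in\rho_Y(\mathrm{Frob}_w)$. Apply the Lang–Weil estimate to the twist of the residue cover corresponding to $r$. It gives a point $y\in Y^\circ(\mathbb F_v)$ whose Frobenius maps to $r$. Since $f$ is smooth at $y$, this point lifts to $x\in X_t(K_v)$. The section $x$ meets $Y$ with multiplicity $n$ and meets no other component. The formula for invariants in terms of residues [Ha94, Corollaire 2.4.3] gives $e_v(x)=nr$.

In case (3), a local point extends to a section meeting the divisor $f^*m$ with multiplicity one. It therefore passes through a smooth point of the reduced fiber. The unique geometric component through that point has multiplicity one and is fixed by Frobenius. $\square$

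Now let $M\subset D$ be a nonempty set of rational points, and assume that the fibers over $D'=D\setminus M$ are pseudo-split. Define
$$A_0=\langle\,r-r' : r,r'\in R_m(\sigma),\ m\in D',\ \sigma\in\Gamma_m\,\rangle\subset A.$$
For $m\in D'$ the set $R_m(\sigma)$ is nonempty and lies in a single coset of $A_0$. Denote this coset by $\varphi_m(\sigma)\in A/A_0$.

On each $\Gamma_Y$, the function $\varphi_m$ is induced by $\rho_Y$, so it is a homomorphism there. These subgroups cover $\Gamma_m$. Hence $\varphi_m$ is a cyclic character. Put
$$B_1=\{\alpha\in B:\ \alpha\text{ kills }A_0\text{ and }\alpha\circ\varphi_m\text{ is a homomorphism for all }m\in D'\}.$$
Let $A_1\subset A$ be the annihilator of $B_1$. In the notation of §2, we have $A_1/A_0=(A/A_0)^\circ$.

**Lemma 3.2.** *If the fibers over $D'$ are mild, then $A_1=A_0$.*

*Proof.* By Lemma 2.2, $d\varphi_m$ is a homomorphism for every orbit length $d$ in $\mathcal Y_m$. The same is then true for the greatest common divisor of these lengths, which is prime to $|A|$. Thus $\varphi_m$ is a homomorphism. $\square$

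## 4. The fibration method

### 4.1. Known results

We use four results.

**(a) Specialization** ([Ha97, Théorème 2.3.1], [HW16, Proposition 4.1]). For $t\in U(K)$ outside a thin set, $B$ surjects onto $\mathrm{Br}(X_t)/\mathrm{Br}(K)$.

**(b) The formal lemma** ([Ha94, Corollaire 2.6.1]). Let $V\subset X$ be dense and open, and let $B'\subset\mathrm{Br}(V)$ be finite. Every neighborhood of a point of $X(\mathbf A_K)^{\mathrm{Br}}$ contains a point of $V(\mathbf A_K)$ orthogonal to $B'$.

**(c) Thin sets** ([Se08, §3.6]). Let $Z$ be thin. Outside any given finite set of places, one can find finitely many places $v$ and elements $t_v\in\mathcal O_v$ not meeting $D$, such that every $t\in K$ close enough to these $t_v$ lies outside $Z$.

**(d) Split values** ([HW16, Theorems 9.11 and 9.14], [Ma18]). Let $M\subset K$ be finite, with $|M|\le2$ or $K=\mathbb Q$. Let $L/K$ be finite and Galois, and let $b_a\in K^*$ for $a\in M$. Let $S$ be a finite set containing the archimedean places, the places ramified in $L$, and those where some $b_a$ is not a unit. Suppose that elements $t_v\in K_v$, for $v\in S$, satisfy
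$$t_v-a\in b_a\,N\big((L\otimes K_v)^*\big)\qquad(a\in M).$$
Then there is $t_0\in K$, arbitrarily close to the $t_v$, such that every $v\notin S$ with $v(t_0-a)>0$ for some $a\in M$ splits completely in $L$.

### 4.2. The main construction

We keep the setting of §3, and assume that $|M|\le2$ or $K=\mathbb Q$.

**Proposition 4.1.** *Let $Z$ be thin and let $\mathcal N\subset X(\mathbf A_K)$ be an open neighborhood of a point of $X(\mathbf A_K)^{\mathrm{Br}}$. There exist $t_0\in U(K)\setminus\{\infty\}$, a point $z\in X_{t_0}(\mathbf A_K)$ and a finite set $\Sigma$ of places with the following properties.*

1. *We have $e(z)\in A_1$.*
2. *Suppose that $t\in K$ and $z'\in X_t(\mathbf A_K)$ are close enough to $t_0$ and $z$ at the places of $\Sigma$. Then $t\notin Z$, and every element of $e(z')+A_0$ equals $e(z'')$ for some $z''\in X_t(\mathbf A_K)\cap\mathcal N$.*

*Proof.* *Step 1: correcting the classes.* Fix $a_1\in M$. For $\alpha\in B_1$, the function $\alpha\circ\varphi_m$ is a character of $\mathrm{Gal}(L/K(m))$. We may therefore define
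$$\beta_\alpha=\sum_{m\in D'}\mathrm{Cores}_{K(m)/K}\Big(\alpha\circ\varphi_m,\ \frac{t-\theta_m}{t-a_1}\Big)\in\mathrm{Br}(U),\qquad \alpha'=\alpha-f^*\beta_\alpha .$$
Let $v\notin S_0$ and $t\in U(K_v)$. Suppose that either $t$ does not meet $M$, or $v$ splits completely in $L$. We claim that there is $x\in X_t(K_v)$ with
$$\mathrm{inv}_v\,\alpha'(x)=0\quad\text{for all }\alpha\in B_1.\tag{4.1}$$
There are three cases.

- If $t$ does not meet $D$, then $\beta_\alpha(t)=0$, and we apply Lemma 3.1(1).
- If $t$ meets $(m,w)$ with multiplicity $n$ and $m\in D'$, then $\mathrm{inv}_v\beta_\alpha(t)=n\,\alpha(\varphi_m(\mathrm{Frob}_w))$. Every point given by Lemma 3.1(2) satisfies (4.1).
- If $t$ meets $M$, then all the characters $\alpha\circ\varphi_m$ are trivial above $v$, so $\beta_\alpha(t)=0$. We apply Lemma 3.1(2) with $r=0$.

*Step 2: the formal lemma.* Apply (b) to $V=f^{-1}(U\setminus\{\infty\})$. We take the group generated by the $\alpha'$ and by the classes $(\chi,t-a)$, where $a\in M$ and $\chi$ is a character of $\mathrm{Gal}(L/K)$. We obtain $(y_v)\in V(\mathbf A_K)\cap\mathcal N$. Put $t_v=f(y_v)$.

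The idele $(t_v-a)_v$ is killed by all the characters $\chi$. By class field theory it is the product of an element $b_a\in K^*$ and the norm of an idele of $L$.

Choose a finite set $S_1\supset S_0$ containing the archimedean places and the places at which $\mathcal N$ imposes a condition. Take it so large that, outside $S_1$, the $b_a$ are units and the $\alpha'(y_v)$ vanish. Then
$$\sum_{v\in S_1}\mathrm{inv}_v\,\alpha'(y_v)=0\qquad(\alpha\in B_1).\tag{4.2}$$

*Step 3: auxiliary places.* Choose finitely many generators $r-r'$ of $A_0$, with $r,r'\in R_m(\sigma)$. For each of them, use Chebotarev's theorem to choose $|A|$ places $v\notin S_1$ lying below a degree one place $w$ of $K(m)$ with Frobenius $\sigma$. We take all these places distinct, and call their set $S_2$. For $v\in S_2$, redefine $t_v$ to be an element meeting $(m,w)$ with multiplicity one.

Choose a further finite set $S_3$, with elements $t_v$, as in (c). For $v\in S_2\cup S_3$, the elements $(t_v-a)/b_a$ are units and $L$ is unramified, so these elements are local norms.

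*Step 4: the fiber.* Apply (d) with $\Sigma=S_1\cup S_2\cup S_3$ to obtain $t_0$. For $v\in S_1$, the implicit function theorem gives $z_v\in X_{t_0}(K_v)$ close to $y_v$.

For $v\notin S_1$, Step 1 applies and gives $z_v$ satisfying (4.1). At a place of $S_2$ attached to $r-r'$, we choose this point with $e_v(z_v)=r'$.

By (4.1) and (4.2), the point $z$ is orthogonal to every $\alpha'$. The reciprocity law for $\beta_\alpha(t_0)\in\mathrm{Br}(K)$ shows that it is orthogonal to $B_1$. This proves (1).

Let $t$ and $z'$ be as in (2). The conditions at $S_3$ give $t\notin Z$, and those at $S_1$ give $z'\in\mathcal N$. At a place of $S_2$, the element $t$ still meets $(m,w)$ with multiplicity one, and $e_v(z'_v)=r'$. By Lemma 3.1(2) we may replace $z'_v$ by a point with invariant $r$. Each generator of $A_0$ is available $|A|$ times, so such replacements change $e(z')$ by any element of $A_0$. $\square$

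### 4.3. Proofs of the main results

*Proof of Theorem 1.1.* If $M$ is empty, add a rational point to it. Choose $U$ disjoint from $M$, and enlarge $Z$ to contain the thin set of (a).

By Lemma 3.2, the point $z$ of Proposition 4.1 satisfies $e(z)\in A_0$. Part (2) of that proposition, with $t=t_0$, gives $z''\in X_{t_0}(\mathbf A_K)\cap\mathcal N$ with $e(z'')=0$. Since $t_0\notin Z$, this point is orthogonal to $\mathrm{Br}(X_{t_0})$. $\square$

*Proof of Theorem 1.2, (3)⇒(1).* Choose the coordinate so that $0$ and $\infty$ lie in $U$. Then remove $0$ from $U$ and take $M=\{0\}$. Thus $R_0(\sigma)=\{0\}$ for all $\sigma$.

Let $n=|A|$. Enlarge $Z$ to contain the thin set of (a), and so that for $t_0\notin Z$ the polynomials $t_0T^n-\theta_m$, for $m\in D'$, are irreducible over $L$. Take $t_0$, $z$ and $\Sigma$ from Proposition 4.1.

The functions $\varphi_m$ need not form a balanced datum. We correct this by the substitution $t=t_0s^n$. Let $\eta_m$ be a root of $t_0T^n-\theta_m$, and let $\varphi'_m$ be the restriction of $\varphi_m$ to $\Gamma_{K(\eta_m)}$. The datum $(\eta_m,\varphi'_m)$ takes values in $A/A_0$. It is balanced, because for almost all $v$
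$$\sum_{w'\mid v}\varphi'_m(\mathrm{Frob}_{w'})=n\sum_{w\mid v}\varphi_m(\mathrm{Frob}_w)=0 .$$
Moreover, $\Gamma_{K(\eta_m)}$ surjects onto $\mathrm{Gal}(L/K(m))$. The subgroup $(A/A_0)^\circ$ of the new datum is therefore still $A_1/A_0$.

Choose an admissible set $S\supset\Sigma\cup S_0$ outside which $e_v(z_v)=0$ and the elements $t_0$ and $t_0-\theta_m$ are units. Let $\Phi'_S$ be the function attached to the new datum. By Lemma 2.3(1),
$$\Phi'_S(s)=\sum_{m\in D'}\varphi_{m,S}(t_0s^n-\theta_m).\tag{4.3}$$
In particular $\Phi'_S(1)=0$. Since $e(z)\in A_1$, statement (P) gives $s\in K$, as close to $1$ at $S$ as we wish, such that $\Phi'_S(s)=-e(z)$ in $A/A_0$.

Put $t=t_0s^n$. Choose $z'_v\in X_t(K_v)$ close to $z_v$ for $v\in S$, and by Lemma 3.1 for $v\notin S$. We compare $e_v(z'_v)$, for $v\notin S$, with the contribution of $v$ to (4.3).

- If $v(t)\ge0$, they agree modulo $A_0$, by the definition of $\varphi_m$.
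- If $v(t)<0$, then $t$ does not meet $D$, so $e_v(z'_v)=0$. The contribution of $v$ also vanishes, since each $w(t-\theta_m)=v(t)$ is divisible by $n$.

Consequently
$$e(z')\equiv e(z)+\Phi'_S(s)\equiv0\pmod{A_0}.$$
Proposition 4.1(2) and (a) now give a point of $X_t(\mathbf A_K)^{\mathrm{Br}}\cap\mathcal N$ with $t\notin Z$. $\square$

*Proof of Corollary 1.3.* Suppose that some $\sigma\in\Gamma_m$ fixes no element of $\mathcal Y_m$. Chebotarev's theorem and Lemma 3.1(3) then give infinitely many rational fibers without points over some $K_v$. Hence all fibers are pseudo-split, as observed in [LS16], and (F) holds by Theorem 1.1 or Theorem 1.2.

If $X(\mathbf A_K)^{\mathrm{Br}}\neq\varnothing$, then (F) gives infinitely many unobstructed fibers. If this set is empty, every smooth rational fiber has empty Brauer–Manin set, by functoriality. $\square$

## 5. From fibrations to parity

### 5.1. The converse

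The implication (1)⇒(2) of Theorem 1.2 is trivial. It remains to deduce (P) from (2).

*Proof of Theorem 1.2, (2)⇒(3).* Fix a balanced datum, an admissible set $S$, an open set $\Omega$, a point $t_0\in K\cap\Omega$ different from the $\theta_i$, and $\delta\in A^\circ$. We look for $t\in K\cap\Omega$ with $\Phi_S(t)=\Phi_S(t_0)+\delta$.

Put $K_i=K(\theta_i)$. Let $L_i/K_i$ be the Galois extension cut out by $\varphi_i$, with group $G_i$. Let $P_i\subset K_i^*$ consist of the elements which are local norms from $L_i$ at all places above $S$.

If a character $\xi$ of $A$ kills all the groups $\varphi_{i,S}(P_i)$, then all the $\xi\circ\varphi_i$ are homomorphisms, by Lemma 2.3(2). The sum of these groups therefore contains $A^\circ$. Choose $c_i\in P_i$ with $\sum_i\varphi_{i,S}(c_i)=\delta$, and put $b_i=c_i(t_0-\theta_i)$.

Let $E_i=\prod_CL_i^C$, where $C$ runs over the cyclic subgroups of $G_i$. Consider the equations
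$$\lambda-\theta_i\mu=b_i\,N_{E_i/K_i}(x_i)\qquad(1\le i\le r)\tag{5.1}$$
in $\mathbb A^2\times\prod_i\mathrm{Res}_{E_i/K}\mathbb A^1$. Over $\bar K$ they become one equation $\lambda-\theta\mu=b_\theta\prod_jx_{\theta,j}$ for each conjugate $\theta$ of each $\theta_i$. Let $W$ be the open subset where $(\lambda,\mu)\ne(0,0)$ and, for each $\theta$, at most one $x_{\theta,j}$ vanishes.

The map $(\lambda:\mu):W\to\mathbb P^1$ is smooth. Away from the $\theta_i$, its fibers are torsors under tori. The geometric components of the fiber over $\theta_i$ form the Galois set $\coprod_CG_i/C$, on which every element of $G_i$ has a fixed point. Hence $W$ is an open subset of a pencil $X$ of the kind allowed in (2).

We next show that $\mathrm{Br}(X)$ is constant. Over $\bar K$, the locus where all the $x_{\theta,j}$ are nonzero is the product of a torus and the complement of some lines in $\mathbb A^2$. It is rational and has trivial Picard group. Its units modulo constants are freely generated by the $x_{\theta,j}$. The divisors of these functions are exactly the distinct prime divisors in its complement. It follows that
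$$\bar K[W]^*=\bar K^*,\qquad \mathrm{Pic}(W_{\bar K})=0 .$$
So every algebraic Brauer class on $W$ is constant. Since $X_{\bar K}$ is rational, every class in $\mathrm{Br}(X)$ is algebraic, and hence constant.

For $v\in S$ we take a point of $W(K_v)$ with $(\lambda,\mu)=(t_0,1)$. We choose $x_{i,C}=1$ for $C\neq1$, and choose $x_{i,1}\in L_i\otimes K_v$ of norm $c_i^{-1}$.

For $v\notin S$, the algebra $E_i$ has a place of degree one above each place of $K_i$ over $v$, because the decomposition groups are cyclic. The local norm maps are then surjective, so $W(K_v)\ne\varnothing$.

By (F), some smooth fiber, which compactifies a torsor under a torus, has a point of its Brauer–Manin set close to our points at $S$. On such a variety the rational points are dense in the Brauer–Manin set [Sa81]. We obtain $(\lambda,\mu,x)\in W(K)$ close to the chosen points at $S$.

The restriction of $\varphi_i$ to each $C$ is a homomorphism. It is zero if $C=1$, and $x_{i,C}$ is close to $1$ at $S$ if $C\ne1$. Lemma 2.3 therefore gives $\varphi_{i,S}(N_{E_i/K_i}x_i)=0$. Since the datum is balanced, we also have $\sum_i\varphi_{i,S}(\mu)=0$. For $t=\lambda/\mu\in\Omega$, equation (5.1) yields
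$$\Phi_S(t)=\sum_i\varphi_{i,S}(b_i)=\Phi_S(t_0)+\delta.\qquad\square$$

### 5.2. Two examples

**Remark 5.1.** Let $g$ be an irreducible cubic whose discriminant $a$ is not a square. Let $gh$ and $P$ be separable polynomials of even degree. Consider the pencil of conic bundle surfaces
$$y^2-az^2=P(t)\,g(x)h(x).$$
Above a root of $P$, we have the two components $y=\pm\sqrt a\,z$. Blowing up the singular points $y=z=g(x)=0$ gives three further components of multiplicity one, indexed by the roots of $g$.

Every element of $S_3$ is even or fixes a letter, and $\gcd(2,3)=1$. These fibers are therefore mild, although in general they are not split. The other fibers are split. Theorem 1.1 gives (F) for every $P$, over every number field.

The next example shows what happens when all orbit lengths are even. For $c\in\mathbb Q^*$, let $\omega(c)$ be the sum of $v_p(c)$ over the primes $p$ for which neither $13$ nor $17$ is a square in $\mathbb Q_p$.

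**Proposition 5.2.** *Let $P\in\mathbb Q[t]$ be separable, with a root $\theta$ such that $\mathbb Q(\theta)$ is linearly disjoint from $\mathbb Q(\sqrt{13},\sqrt{17})$. Let $X\to\mathbb P^1$ be a pencil birational, over $\mathbb P^1$, to*
$$y^2-13z^2=P(t)(x^2-17)(x^2-221).$$
*Then $X(\mathbf A_{\mathbb Q})^{\mathrm{Br}}\neq\varnothing$. For all but finitely many $t\in\mathbb Q$, the fiber $X_t$ is everywhere locally soluble, and it has a Brauer–Manin obstruction if and only if $\omega(P(t))$ is odd.*

*Proof.* In each completion of $\mathbb Q$, one of $13$, $17$ and $221$ is a square. This gives local points. The Brauer groups of the generic fiber and of the rational fibers in question are generated, modulo constants, by $\alpha=(13,x^2-221)$; see [Sk01, §7.1].

If $13$ or $17$ is a square in $\mathbb Q_v$, then $\alpha$ vanishes on local points. In the second case this is because $\mathbb Q_v(\sqrt{13})=\mathbb Q_v(\sqrt{221})$.

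Otherwise $v=p$ is odd and unramified, and $x^2-17$ is a norm from $\mathbb Q_p(\sqrt{13})$. The equation then gives $\mathrm{inv}_p\,\alpha=\frac12v_p(P(t))$. This proves the assertion about the fibers.

Let $\gamma\in\mathrm{Br}(X)$, and write $\gamma=\varepsilon\alpha+f^*\beta$ with $\varepsilon\in\{0,1\}$ and $\beta\in\mathrm{Br}(\mathbb Q(t))$. The class $\gamma$ vanishes on $X(\mathbb Q_p)$ for almost all $p$. Evaluate it on fibers meeting $\theta$ with multiplicity one.

If $\varepsilon=1$, Chebotarev's theorem shows that the residue of $\beta$ at $\theta$ is the indicator function of a single nonzero element of $\mathrm{Gal}(\mathbb Q(\sqrt{13},\sqrt{17})/\mathbb Q)$. This is not a homomorphism, so $\varepsilon=0$.

The same evaluation at every closed point shows that $\beta$ has no residues. Thus $\gamma$ is constant, and $X(\mathbf A_{\mathbb Q})^{\mathrm{Br}}=X(\mathbf A_{\mathbb Q})\neq\varnothing$. $\square$

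For this pencil, the conclusion of Corollary 1.3 holds exactly when $\omega(P(t))$ is even for infinitely many $t\in\mathbb Q$. We do not know how to prove this for a general polynomial of large degree.

## References

[BB14] R. de la Bretèche and T. D. Browning, *Contre-exemples au principe de Hasse pour certains tores coflasques*, J. Théor. Nombres Bordeaux 26 (2014).

[Br18] M. Bright, *Obstructions to the Hasse principle in families*, Manuscripta Math. 157 (2018).

[CT14] J.-L. Colliot-Thélène, *Groupe de Brauer non ramifié d'espaces homogènes de tores*, J. Théor. Nombres Bordeaux 26 (2014).

[CTP00] J.-L. Colliot-Thélène and B. Poonen, *Algebraic families of nonzero elements of Shafarevich–Tate groups*, J. Amer. Math. Soc. 13 (2000).

[CTS80] J.-L. Colliot-Thélène and J.-J. Sansuc, *La descente sur les variétés rationnelles*, Journées de géométrie algébrique d'Angers, 1980.

[CTSk26] J.-L. Colliot-Thélène and A. N. Skorobogatov, *Hasse principles from BSD for small Selmer corank*, arXiv:2612.02859.

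[GHS03] T. Graber, J. Harris and J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. 16 (2003).

[Ha94] D. Harari, *Méthode des fibrations et obstruction de Manin*, Duke Math. J. 75 (1994).

[Ha97] D. Harari, *Flèches de spécialisations en cohomologie étale et applications arithmétiques*, Bull. Soc. Math. France 125 (1997).

[HL23] K. Huang and Y. Liang, *Hasse principle violation for algebraic families of del Pezzo surfaces of degree 4 and hyperelliptic curves of genus congruent to 1 modulo 4*, arXiv:2312.11204.

[HW16] Y. Harpaz and O. Wittenberg, *On the fibration method for zero-cycles and rational points*, Ann. of Math. 183 (2016).

[HWW22] Y. Harpaz, D. Wei and O. Wittenberg, *Rational points on fibrations with few non-split fibres*, J. reine angew. Math. 791 (2022).

[LS16] D. Loughran and A. Smeets, *Fibrations with few rational points*, Geom. Funct. Anal. 26 (2016).

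[LSS20] D. Loughran, A. N. Skorobogatov and A. Smeets, *Pseudo-split fibers and arithmetic surjectivity*, Ann. Sci. Éc. Norm. Supér. 53 (2020).

[Ma18] L. Matthiesen, *On the square-free representation function of a norm form and nilsequences*, J. Inst. Math. Jussieu 17 (2018).

[Sa81] J.-J. Sansuc, *Groupe de Brauer et arithmétique des groupes algébriques linéaires sur un corps de nombres*, J. reine angew. Math. 327 (1981).

[Se08] J.-P. Serre, *Topics in Galois theory*, 2nd ed., A K Peters, 2008.

[Sk01] A. N. Skorobogatov, *Torsors and rational points*, Cambridge University Press, 2001.

[Te24] J. Teräväinen, *On the Liouville function at polynomial arguments*, Amer. J. Math. 146 (2024).
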